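\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\mrd}{\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}

\title{Vortex sheets in the XY model and in lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, at low temperature, the XY and Villain models on $\Z^d$ with $d\geq4$ have Gibbs states which are not translation invariant. These states contain a rigid \emph{vortex sheet}. This answers a question raised by Fr\"ohlich and Pfister in 1983, and is the counterpart for a continuous symmetry of Dobrushin's theorem on Ising interfaces.

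The same proof produces monopole sheets in $U(1)$ lattice gauge theory for $d\geq5$. It covers the Wilson action, the Villain action and the subdivided actions which lie between them.

For the spin $O(N)$ model, we show that translation invariance is broken when $d\geq N+3$, above an explicit inverse temperature.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}

Theorem~\ref{thm:main} below shows that, in dimension four and higher, the XY model at low temperature can hold a flat sheet of vortices at a fixed place in the lattice. In particular, it has infinitely many Gibbs states which are not translation invariant. The result holds for the class of actions described in Section~\ref{sec:assump}, and for Abelian gauge fields as well as for spins.

One may compare it with the theorem of Dobrushin~\cite{Dob72} that the Ising model has rigid interfaces when $d\geq3$. See also the short proof by van Beijeren~\cite{vB75}, and~\cite{AGP26} for recent results on rigid surfaces. For gauge theories with a finite Abelian group, rigid flux sheets were constructed by Borgs~\cite{Borgs84}.

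When the symmetry is continuous, an interface can be smeared out. Fr\"ohlich and Pfister~\cite{FP83} proved that the surface tension of the XY model vanishes. They also proved that, for all but countably many temperatures, its periodic Gibbs states are translation invariant. They then raised the possibility that, for $d\geq4$, translation invariance is broken by a defect of codimension two, namely a vortex sheet. Such a sheet interacts with itself and with the thermal vortices through massless spin waves, so Dobrushin's expansion does not apply to it. We know of no earlier construction, in any dimension, of a non-translation-invariant Gibbs state for the nearest-neighbour $O(N)$ model on $\Z^d$ with $N\geq2$.

The carpet actions of Example~\ref{ex:carpet} come from the subdivision principle of Chevyrev and Garban~\cite{CG24}, see also~\cite[Appendix~A]{AHPS21} for spins: the weight of a cell which is cut into pieces is the convolution of the weights of the pieces. They cut each plaquette into a finer and finer \emph{carpet} in order to carry the Ginibre inequality from the Wilson action to the Villain action. In our proof, taking a convolution square root of the weight, which resembles cutting cells in half, gives an inequality which remains valid in the presence of a vortex sheet. Moreover, subdivided actions have a corner at the angle $\pi$, and this corner pins the sheet to the lattice. The Wilson action has no corner and requires a separate computation.

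Two ideas are borrowed. The first is to use reflection positivity only in the directions parallel to a defect, as Shlosman and Vignaud~\cite{SV07} did for interfaces. We implement it with the transfer operator argument of Fr\"ohlich, Simon and Spencer~\cite{FSS76}. The second is to force an odd number of defects by boundary conditions twisted with charge conjugation, which comes from the physics literature~\cite{KW91,DKRS00}.

Apart from standard facts on Gibbs states and trace ideals, the proof of Theorem~\ref{thm:main} is self-contained.

\subsection{Preliminaries}

Let $\T=\R/2\pi\Z$, equipped with its Haar probability measure. For $s\in\T$, we write $[s]$ for its representative in $(-\pi,\pi]$ and set $|s|=|[s]|$. Distances on lattices are taken in the supremum norm.

A $p$-cell of $\Z^d$ is a pair $(x,I)$ made of a base point $x\in\Z^d$ and a set $I\subset\{1,\ldots,d\}$ of $p$ directions. A $p$-form is a function on $p$-cells. Its coboundary is given, for $I=\{i_0<\cdots<i_p\}$, by
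\[
\mrd\theta(x,I)=\sum_{r=0}^p(-1)^r\big(\theta(x+e_{i_r},I\setminus\{i_r\})-\theta(x,I\setminus\{i_r\})\big)\;,
\]
and satisfies $\mrd\mrd\theta=0$.

Fix $k\in\{0,1\}$. A configuration is a $\T$-valued $k$-form $\theta$, so that $k=0$ corresponds to a spin system and $k=1$ to a $U(1)$ gauge theory. We call the $(k+1)$-cells \emph{faces}. They are the edges if $k=0$ and the plaquettes if $k=1$. We write $F=\mrd\theta$.

Let $w\colon\T\to(0,\infty)$ be continuous and even. A \emph{Gibbs state} for $w$ is a probability measure on configurations such that, for every finite set $\Lambda$ of $k$-cells, the conditional law of $\theta|_\Lambda$ given $\theta|_{\Lambda^c}$ has density proportional to $\prod_f w(F_f)$. The product is over the faces whose boundary meets $\Lambda$. The two main examples are the Wilson and Villain weights
\[
W_\beta(s)=e^{\beta(\cos s-1)}\;,\qquad V_\beta(s)=\sum_{j\in\Z}e^{-\frac\beta2(s+2\pi j)^2}\;.
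\]
The XY model is the case $k=0$, $w=W_\beta$.

Set $n=k+2$ and $m=d-n$, and write $x=(y,z)\in\Z^n\times\Z^m$. A cell $(x,I)$ is \emph{transverse} if $I\subset\{1,\ldots,n\}$ and \emph{longitudinal} otherwise. We identify $\Z^m$ with $\{0\}\times\Z^m$.

\subsection{Main result}

\begin{definition}[Charge]
Let $J=\frac1{2\pi}\mrd[F]$, which is an integer-valued $n$-form. The charge at $x$ is
\[
q(x)=J(x,\{1,\ldots,n\})\;.
\]
It is the vorticity of a plaquette if $k=0$, and the magnetic charge of a cube if $k=1$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $k\in\{0,1\}$ and $d\geq k+4$. Let $w_\beta$ be $W_\beta$, $V_\beta$, or any other family satisfying Assumption~\ref{assump} below. There exist $\beta_0,c>0$ such that, for every $\beta\geq\beta_0$, there is a Gibbs state $\mu$ for $w_\beta$ which is invariant under $\Z^m$ and satisfies
\begin{equation}\label{eq:main}
\mu\big(q(0,z)=1\big)\geq1-e^{-c\beta}\qquad\text{for all }z\in\Z^m\;.
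\end{equation}
The state $\mu$ has infinitely many distinct translates. In particular, it is neither translation invariant nor periodic.
\end{theorem}

The charge is invariant under rotations of the spins when $k=0$, and under gauge transformations when $k=1$. Hence $U(1)$ lattice gauge theory in $d\geq5$ has infinitely many Gibbs states at weak coupling.

With one more longitudinal dimension no pinning is needed, and we can treat non-Abelian spins. The $O(N)$ model has spins $\sigma_x\in\mathbb S^{N-1}$ and weight $e^{\beta\sigma_x\cdot\sigma_{x'}}$ on every edge. For $m\geq3$, let
\[
G_m=\int_{[-\pi,\pi]^m}\frac1{E(p)}\frac{\mrd p}{(2\pi)^m}<\infty\;,\qquad E(p)=2\sum_{j=1}^m(1-\cos p_j)\;.
\]

\begin{theorem}\label{thm:ON}
Let $N\geq2$, $d\geq N+3$ and $\beta>NG_{d-N}$. The $O(N)$ model on $\Z^d$ has a Gibbs state $\mu$ such that
\[
|\mu(\sigma_x)|^2\geq1-NG_{d-N}/\beta>0\qquad\text{for all }x\in\Z^d\;,
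\]
and such that $0$ is in the convex hull of the vectors $\mu(\sigma_{(y,0)})$, $y\in\{0,1\}^N$. In particular, $\mu$ is not translation invariant.
\end{theorem}

Theorem~\ref{thm:ON} is proved at the end of Section~\ref{sec:proof}.

\begin{remark}
The condition $d\geq4$ for the XY model is expected to be optimal, because a vortex line in $\Z^3$ should wander. We do not prove this, and we make no claim of optimality in Theorem~\ref{thm:ON}. Our states are limits of twisted periodic systems. We do not study the fixed boundary conditions considered in~\cite{FP83}, and we do not show that the sheet in~\eqref{eq:main} is the only one present.
\end{remark}

\subsection{Idea of proof}

We work on a torus which is twisted so that every transverse slice has odd total charge. There are three difficulties.
\begin{enumerate}
\item \emph{Estimates which do not feel the sheet.} On a torus of transverse size $L$, a vortex sheet costs an energy of order $\log L$ per unit area. A comparison with the untwisted model therefore loses too much. In Section~\ref{sec:twisted} we instead cut the longitudinal faces in half and insert a rotation at each cut. This shows that $F$ is small on most longitudinal faces, uniformly in $L$.
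\item \emph{Pinning.} The sheet could still drift slowly. To do so it must cross transverse faces, and $F$ then stays close to $\pi$ on a large patch of them. Lemma~\ref{lem:pin} shows that this is unstable. The XY model is a borderline case. An edge with $F=\pi$ has conductance $-1$ in the Hessian of the energy, while the rest of $\Z^2$, with unit conductances, has effective conductance exactly $+1$ between its endpoints. The frustration of the two adjacent plaquettes decides the sign.
\item \emph{Finding the sheet.} A slice contains of order $L^n$ thermal charges. In Section~\ref{sec:cylinder} we remove them without changing the parity of the total charge. This is the only step which uses $m\geq2$.
\end{enumerate}

\section{Assumption on actions}\label{sec:assump}

We denote convolution on $\T$ by $\star$. For $u\colon\T\to\R$, we write
\[
D_u(s,t)=u(s+t)+u(s-t)-2u(s)\;.
\]

\begin{assumption}\label{assump}
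The functions $w_\beta\colon\T\to(0,\infty)$, $\beta>0$, are continuous and even, and have the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{a:half} A face can be cut in half: $w_\beta=r_\beta\star r_\beta$ for some real and even $r_\beta\in L^2(\T)$.
\item\label{a:lim} As $\beta\to\infty$, $u_\beta=-\beta^{-1}\log w_\beta$ converges uniformly to a function $u$ which is strictly increasing on $[0,\pi]$.
\item\label{a:corner} Either $u=1-\cos$, or $u$ has a corner at $\pi$. The latter means that there exist $C,\gamma>0$ such that $D_u(s,t)\leq Ct^2$ for all $s\in\T$, $t\in\R$, and $u(\pi-t)\leq u(\pi)-\gamma t$ for all small $t>0$.
\end{enumerate}
\end{assumption}

\begin{example}[Wilson action]
The Fourier coefficients of $W_\beta$ are non-negative and summable, as one sees by expanding $e^{\beta\cos s}$. Their square roots define $r_\beta$. Conditions~\ref{a:lim} and~\ref{a:corner} hold with $u=1-\cos$.
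\end{example}

\begin{example}[Cable and carpet actions]\label{ex:carpet}
Fix $\ell\geq2$ and let $w_\beta=W_{\ell\beta}^{\star\ell}$. For $k=0$, this is the XY model with every edge cut into $\ell$ segments. For $k=1$ and $\ell$ a square, it is the Wilson theory on the carpet graph, see~\cite[Sections~3--4]{CG24}. Condition~\ref{a:half} is stable under convolution. By Laplace's method, \ref{a:lim} holds with
\[
u(s)=\min_{s_1+\cdots+s_\ell=s}\ \ell\sum_{i=1}^\ell(1-\cos s_i)=\min_{j\in\Z}\ \ell^2\Big(1-\cos\frac{[s]+2\pi j}\ell\Big)=\ell^2\Big(1-\cos\frac{|s|}\ell\Big)\;.
\]
For the second equality, write $s_i=[s]/\ell+\alpha_{i+1}-\alpha_i$ with $i\in\Z/\ell\Z$. Then $\sum_i\cos s_i$ is a circulant Hermitian form in the variables $e^{\mathrm i\alpha_i}$, with eigenvalues $\cos(([s]+2\pi j)/\ell)$. Thus $u$ is a minimum of functions with second derivative at most $1$, and its left derivative at $\pi$ is $\ell\sin(\pi/\ell)>0$. This gives~\ref{a:corner}.
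\end{example}

\begin{example}[Villain action]
Up to normalisation, $V_\beta$ is the limit of Example~\ref{ex:carpet} as $\ell\to\infty$~\cite{AHPS21,CG24}. It is a positive multiple of $V_{2\beta}\star V_{2\beta}$, and \ref{a:lim} and~\ref{a:corner} hold with $u(s)=|s|^2/2$.
\end{example}

From now on Assumption~\ref{assump} is in force. Constants $c,C>0$ depend only on $k$, $d$ and the family $(w_\beta)$, and so does the meaning of ``$\beta$ large''.

The next lemma takes place in one transverse slice $\Z^n$. It is a quantitative form of the energy barrier which a vortex meets when it crosses an edge. This barrier was computed numerically in~\cite{LAT83}. See~\cite{ADGP14} for rigorous results on the pinning of lattice vortices at zero temperature.

\begin{lemma}\label{lem:pin}
There exist $\eta,\kappa>0$ with the following property. For every face $f_0$ of $\Z^n$, there is a real $k$-form $g$ on $\Z^n$, supported within distance $2$ of the base point of $f_0$, such that
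\[
\Psi(F):=\sum_f D_u\big(F_f,(\mrd g)_f\big)\leq-\kappa
\]
for every $\T$-valued $(k+1)$-form $F$ on $\Z^n$ with $\mrd F=0$ and $|F_{f_0}|\geq\pi-2\eta$.
\end{lemma}

\begin{proof}
By symmetry we may fix $f_0$. The forms with $\mrd F=0$ make up a compact set on which $\Psi$ is continuous. It is therefore enough to find $g$ such that $\Psi(F)<0$ whenever $\mrd F=0$ and $F_{f_0}=\pi$. We take $g=tg_0$ with $t>0$ small.

If $u$ has a corner, choose any $g_0$ with the required support and $(\mrd g_0)_{f_0}=1$. Since $D_u(\pi,t)=2(u(\pi-t)-u(\pi))$, we get $\Psi(F)\leq-2\gamma t+Ct^2<0$.

If $u=1-\cos$, then $D_u(s,t)=t^2\cos s+O(t^4)$ uniformly in $s$. It thus suffices to find $g_0$ such that
\begin{equation}\label{eq:hess}
\sum_f\cos(F_f)\,(\mrd g_0)_f^2\leq-4\;.
\end{equation}

For $k=1$, let $g_0$ be the unit circulation around the plaquette $f_0$ of $\Z^3$. Then $|\mrd g_0|$ equals $4$ on $f_0$, equals $1$ on the twelve other plaquettes which share an edge with $f_0$, and vanishes elsewhere. The sum in~\eqref{eq:hess} is at most $-16+12=-4$.

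For $k=0$, let $f_0$ be the edge of $\Z^2$ from $(0,0)$ to $(1,0)$. Let $g_0$ take the following values on $\{-1,0,1,2\}\times\{-1,0,1\}$ and vanish elsewhere:
\[
\begin{array}{rrrr}
0&-1&1&0\\
-1&-4&4&1\\
0&-1&1&0
\end{array}
\]
Then $(\mrd g_0)^2$ equals $64$ on $f_0$. It equals $9$, $9$ and $4$ on the other three sides of each of the two plaquettes containing $f_0$. On all remaining edges it sums to $2\cdot9+14=32$.

In each of these two plaquettes, the values of $F$ on the other three sides satisfy $s_1+s_2+s_3=\pi$, for a suitable choice of orientations. With $\xi=|\cos\frac{s_1+s_2}2|\in[0,1]$, we have $\cos s_3=1-2\xi^2$, and so
\[
9\cos s_1+9\cos s_2+4\cos s_3\leq18\xi+4-8\xi^2\leq14\;.
\]
The sum in~\eqref{eq:hess} is thus at most $-64+2\cdot14+32=-4$.
\end{proof}

\section{Partition function of twisted theories}\label{sec:twisted}

Let $L$ and $M$ be large integers. We consider configurations on $\Z^d$ such that, for every $k$-cell $b$,
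\begin{equation}\label{eq:twist}
\theta_{b+Le_1}=-\theta_b\;,\qquad\theta_{b+Le_i}=\theta_b\quad(2\leq i\leq n)\;,\qquad\theta_{b+Me_j}=\theta_b\quad(j>n)\;.
\end{equation}
Define a $\T$-valued $(k+1)$-form $\tau$ by setting $\tau(x,I)=\pi$ if $I=\{2,\ldots,n\}$ and $x_2,\ldots,x_n\in L\Z$, and $\tau(x,I)=0$ otherwise. Note that $\mrd\tau=0$. In the twisted theory we set
\[
F=\mrd\theta+\tau\;,
\]
and we define $J$ and $q$ from $F$ as before. We still have $\mrd F=0$. Since $-\pi=\pi$ in $\T$, the form $F$ also satisfies the relations~\eqref{eq:twist}.

We identify the cells of the torus $(\Z/L\Z)^n\times(\Z/M\Z)^m$ with those based in $[0,L)^n\times[0,M)^m$. For a $\T$-valued function $a$ on the faces of the torus, let
\[
Z(a)=\int\prod_f w_\beta(F_f-a_f)\,\mrd\theta\;.
\]
We denote by $\nu_{L,M}$ the probability measure with density $Z(0)^{-1}\prod_fw_\beta(F_f)$.

\begin{remark}\label{rem:local}
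The twist cannot be detected locally. Indeed, solving on $\Z^n$, we can write $\tau=\mrd\alpha$, where $\alpha$ is invariant under $\Z^m$ and vanishes on longitudinal cells. The configuration $\theta+\alpha$ has coboundary $F$. As $w_\beta$ is even, it obeys the Gibbs condition of the untwisted model in every box whose side is less than $\min(L,M)-4$.
\end{remark}

\begin{lemma}\label{lem:odd}
If $F_f\neq\pi$ for every face $f$, then $\sum_{y\in[0,L)^n}q(y,z)$ is odd for every $z$.
\end{lemma}

\begin{proof}
Let $\Phi(t)$ be the sum of $[F]((y,z),\{2,\ldots,n\})$ over $y\in\{t\}\times[0,L)^{n-1}$. When $\mrd[F]$ is summed over the slice, the differences in the directions $2,\ldots,n$ cancel by periodicity. Since $[-s]=-[s]$ for $s\neq\pi$, we obtain
\[
2\pi\sum_yq(y,z)=\Phi(L)-\Phi(0)=-2\Phi(0)\;.
\]
In $\Phi(0)$, taken modulo $2\pi$, the terms $\mrd\theta$ cancel by periodicity and $\tau$ contributes $\pi$. Hence $\Phi(0)\in\pi+2\pi\Z$.
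\end{proof}

\begin{lemma}\label{lem:cut}
If $a$ vanishes on transverse faces, then $Z(a)\leq Z(0)$. On the ordinary torus $(\Z/M\Z)^d$ without twist, the same inequality holds for every $a$.
\end{lemma}

\begin{proof}
Fix a direction $j>n$. For $t\in\Z/M\Z$, let $\theta_t$ be the restriction of $\theta$ to the hyperplane $x_j=t$. It takes values in a compact Abelian group $X$ which does not depend on $t$. Let $\rho_t(\theta_t)$ be the product of the factors $w_\beta(F_f-a_f)$ over the faces contained in this hyperplane.

The faces between the hyperplanes $t$ and $t+1$ are indexed by the $k$-cells $b$ of a hyperplane. On them $\tau$ vanishes, and
\[
F=\pm(\theta_{t+1}-\theta_t-\mrd\lambda_t)_b\;.
\]
Here $\lambda_t$ collects the variables on the edges in direction $j$ if $k=1$, and is absent if $k=0$.

We now cut each of these faces in half. Let $R$ be the operator on $L^2(X)$ which convolves with $r_\beta$ in every coordinate. It is self-adjoint and Hilbert--Schmidt. Let $P$ be the average over the translations by $\mrd\lambda$, which is an orthogonal projection (the identity if $k=0$). Let $U_t$ be the translation by the values of $a$ on these faces, with the appropriate signs. The operators $R$, $P$ and $U_t$ commute. By Assumption~\ref{assump}\ref{a:half}, the weight of these faces, integrated over $\lambda_t$, is the kernel of $RP\,U_t\,PR$. Therefore
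\[
Z(a)=\Tr\prod_{t\in\Z/M\Z}A_tU_tA_{t+1}^*\;,\qquad A_t=\rho_t^{1/2}RP\;.
\]
Since $U_t$ is unitary, H\"older's inequality for Schatten norms gives
\[
Z(a)\leq\prod_t\|A_t\|_{2M}^2=\prod_t\big(\Tr(A_tA_t^*)^M\big)^{1/M}=\prod_tZ(a^{(t)})^{1/M}\;.
\]
The function $a^{(t)}$ vanishes on the faces which contain the direction $j$, and repeats in every hyperplane the values taken by $a$ in the hyperplane $t$.

If $a$ vanishes on the transverse faces, or on the faces containing a given direction, then so does $a^{(t)}$. Applying the inequality for $j=n+1,\ldots,d$ in turn, we reach $a=0$. On the ordinary torus, we apply it for $j=1,\ldots,d$.
\end{proof}

\begin{corollary}\label{cor:long}
For every $\delta\in(0,\pi)$ there is $c_\delta>0$ such that, for $\beta$ large (depending on $\delta$) and every set $S$ of longitudinal faces of the torus,
\[
\nu_{L,M}\big(|F_f|\geq\delta\text{ for all }f\in S\big)\leq e^{-c_\delta\beta|S|}\;.
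\]
On the ordinary torus, this holds for every set $S$ of faces.
\end{corollary}

\begin{proof}
Let $c_0=\min_{s\in[\delta,\pi]}(u(s)-u(s-\delta))>0$. Fix signs $(\epsilon_f)_{f\in S}$ and let $a$ equal $\epsilon_f\delta$ on $S$ and zero elsewhere. If $\epsilon_f[F_f]\geq\delta$ and $\beta$ is large, then $w_\beta(F_f-a_f)\geq e^{c_0\beta/2}w_\beta(F_f)$. By Lemma~\ref{lem:cut},
\[
1\geq\frac{Z(a)}{Z(0)}\geq e^{c_0\beta|S|/2}\,\nu_{L,M}\big(\epsilon_f[F_f]\geq\delta\text{ for all }f\in S\big)\;.
\]
It remains to sum over the $2^{|S|}$ choices of signs.
\end{proof}

\section{Proof of the main Theorem}\label{sec:proof}

Let $\eta$ and $\kappa$ be as in Lemma~\ref{lem:pin}. For an integer $K$, let $Q=\{0,\ldots,K-1\}^m$. We call a transverse face $f$ \emph{critical} if $|F_{f+z}|\geq\pi-2\eta$ for all $z\in Q$.

\begin{lemma}\label{lem:crit}
There exists $K$ such that the following holds for $\beta$ large and $L,M>K+10$. If $S$ is a set of transverse faces whose base points are at mutual distance more than $K+10$ in the torus, then
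\[
\nu_{L,M}(\text{every }f\in S\text{ is critical})\leq e^{-\beta|S|}\;.
\]
\end{lemma}

\begin{proof}
For $f\in S$, let $g$ be the form given by Lemma~\ref{lem:pin} in the transverse slice of $f$. Let $\varphi^f$ be the $k$-form which equals a copy of $g$ in each of the slices obtained by translating by $z\in Q$, and which vanishes on all other cells.

Suppose that $f$ is critical and consider
\[
\sum_{f'}D_u\big(F_{f'},(\mrd\varphi^f)_{f'}\big)\;.
\]
By Lemma~\ref{lem:pin}, the transverse faces contribute at most $-\kappa K^m$. The form $\mrd\varphi^f$ vanishes on longitudinal faces, except for at most $CK^{m-1}$ of them along the boundary of $Q$. We can thus fix $K$ so that the sum is at most $-3$. The number of non-zero terms is now bounded. Hence, for $\beta$ large, the same sum with $u_\beta$ in place of $u$ is at most $-2$.

Let $\varphi=\sum_{f\in S}\varphi^f$, extended according to~\eqref{eq:twist}, and let $H(\theta)=\sum_{f'}u_\beta(F_{f'})$, where the sum is over the faces of the torus. The forms $\mrd\varphi^f$ have disjoint supports in the torus. On the event under consideration we therefore have
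\[
\Delta(\theta):=H(\theta+\varphi)+H(\theta-\varphi)-2H(\theta)\leq-2|S|\;.
\]
By invariance of the Haar measure, each of $e^{-\beta(H(\theta\pm\varphi)-H(\theta))}$ has mean $1$ under $\nu_{L,M}$. By Cauchy--Schwarz, $e^{-\beta\Delta/2}$ has mean at most $1$. The claim follows from Markov's inequality.
\end{proof}

Call a site $x$ \emph{bad} if, for some $j>n$, the boundary of the cell $(x,\{1,\ldots,n,j\})$ contains a longitudinal $n$-cell on which $J\neq0$. Almost surely no $F_f$ equals $\pi$, in which case $J$ satisfies the relations~\eqref{eq:twist}. The set $B$ of bad sites is thus a well-defined subset of the torus.

\begin{lemma}\label{lem:bad}
For $\beta$ large, $L,M>K+10$, and every set $S$ of sites of the torus,
\[
\nu_{L,M}(S\subset B)\leq e^{-c\beta|S|}\;.
\]
\end{lemma}

\begin{proof}
Let $\delta=\eta/(4mK)$. We claim that every bad site has a \emph{witness} based within distance $K+2$ of it. By this we mean either a critical face, or a longitudinal face with $|F|\geq\delta$.

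Suppose that $x$ has no witness. A longitudinal $n$-cell in the definition above is the product of a transverse face $f$ and an edge in direction $j$. Its boundary consists of $f$, $f+e_j$ and at most four longitudinal faces. Since $\mrd F=0$, the values $F_f$ and $F_{f+e_j}$ are at distance less than $4\delta$ in $\T$. Repeating this along a path, we see that $F_f$ and $F_{f+z}$ are at distance less than $4mK\delta=\eta$ for all $z\in Q$. As $f$ is not critical, it follows that $|F_f|<\pi-\eta$. On the $n$-cell we then have
\[
2\pi|J|<(\pi-\eta)+\pi+4\delta\leq2\pi\;,
\]
so that $J=0$. This proves the claim.

Now choose $S'\subset S$ with $|S'|\geq c|S|$ and mutual distances larger than $3K+20$. There are at most $C^{|S'|}$ ways to assign a witness to each site of $S'$. In each assignment the witnesses are at mutual distance more than $K+10$, and at least half of them are of the same kind. Corollary~\ref{cor:long} and Lemma~\ref{lem:crit} bound the probability by $C^{|S'|}e^{-c\beta|S'|}$, which proves the lemma.
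\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $L$ and let $\nu_L$ be a weak limit point of $\nu_{L,M}$ as $M\to\infty$. It is a $\Z^m$-invariant Gibbs state of the twisted theory on the cylinder $\Gamma=(\Z/L\Z)^n\times\Z^m$. Under any Gibbs state, $F_f\neq\pi$ almost surely, so events depending on finitely many values of $J$ are continuity sets. Hence, with $\varepsilon=e^{-c\beta}$,
\begin{equation}\label{eq:peierls}
\nu_L(S\subset B)\leq\varepsilon^{|S|}\qquad\text{for all finite }S\subset\Gamma\;.
\end{equation}
Apply Lemma~\ref{lem:ergodic} below to the functions $\varepsilon^{-|S|}\mathbf 1_{S\subset B}$. It allows us to replace $\nu_L$ by an ergodic Gibbs state which still satisfies~\eqref{eq:peierls}.

We view $q$ as a function on $\Gamma$ by taking $y\in[0,L)^n$, and we check the two remaining hypotheses of Proposition~\ref{prop:charge} below. Since $\mrd J=0$, the difference $q(x+e_j)-q(x)$ is a signed sum of the values of $J$ on the longitudinal $n$-cells in the boundary of $(x,\{1,\ldots,n,j\})$. It therefore vanishes unless $x$ is bad, which is~\ref{h:grad}. Each of these $n$-cells is shared by exactly two sites of $\Gamma$, and they are neighbours in the same transverse slice. If $J\neq0$ on the cell, both sites are bad and belong to the same cluster. In the sum appearing in~\ref{h:even}, every non-zero value of $J$ thus occurs twice, up to sign, or not at all. This gives~\ref{h:even}.

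Proposition~\ref{prop:charge} and Lemma~\ref{lem:odd} now provide a point $y_L$ and an odd integer $q_L$ such that
\[
\nu_L\big(q(y_L,z)=q_L\big)\geq1-C\varepsilon\qquad\text{for all }z\in\Z^m\;.
\]
An $n$-cell has $2n$ faces, so $|q|<n\leq3$ almost surely, and $q_L=\pm1$. Let $\mu_L$ be the law of $q_L(\theta+\alpha)$, translated so that $y_L$ becomes the origin. By Remark~\ref{rem:local}, every weak limit point $\mu$ of $\mu_L$ as $L\to\infty$ is a Gibbs state on $\Z^d$. It is invariant under $\Z^m$ and satisfies~\eqref{eq:main}, with a smaller constant $c$.

Finally, suppose that $\mu$ has only finitely many translates. Then it is invariant under $(p\Z)^d$ for some $p\geq2$. Let $M$ be a multiple of $p$ and let $S=(p\Z)^d\cap[0,M)^d$. Let $\mathcal E$ be the event that $q(x)\neq0$ for at least half of the sites $x\in S$. By~\eqref{eq:main} and Markov's inequality, $\mu(\mathcal E)\geq\frac12$ for $\beta$ large.

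Let $\PP$ be the untwisted model on $(\Z/M\Z)^d$. A cell with non-zero charge has a face with $|F|\geq\pi/n$, and the cells based at the sites of $S$ have no face in common. By Corollary~\ref{cor:long},
\[
\PP(\mathcal E)\leq2^{|S|}\big(2ne^{-c\beta}\big)^{|S|/2}\leq e^{-|S|}
\]
for $\beta$ large, independently of $p$. Now consider the $k$-cells based in $[0,M)^d$. Their conditional density under $\mu$ and their density under $\PP$ differ only by $O(M^{d-1})$ factors $w_\beta$ and by the normalisation. We conclude that
\[
\tfrac12\leq\mu(\mathcal E)\leq\exp\big(C_\beta M^{d-1}-(M/p)^d\big)\;,
\]
with $C_\beta$ independent of $M$. This is false for $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ON}]
In this proof $n=N$ and $m=d-N\geq3$. Let $R_i$ be the reflection of $\R^N$ which changes the sign of the $i$-th coordinate. Consider the $O(N)$ model on configurations which satisfy $\sigma_{x+Le_i}=R_i\sigma_x$ for $i\leq N$, and which have even period $M$ in the other directions.

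Group the spins of a transverse slice into one vector $S_z\in\R^{NL^N}$, and include the transverse interactions in its a priori law. What remains is a model on $(\Z/M\Z)^m$ with weight $\exp(-\frac\beta2\sum_e|\nabla_eS|^2)$, where $e$ runs over the edges. The Gaussian domination bound of~\cite{FSS76} holds for such a model with any compactly supported a priori law. It states that, for all vectors $h_e\in\R^{NL^N}$,
\begin{equation}\label{eq:GD}
\Big\langle\exp\Big(\sum_eh_e\cdot\nabla_eS-\frac1{2\beta}\sum_e|h_e|^2\Big)\Big\rangle\leq1\;.
\end{equation}
Let $M\to\infty$ along a subsequence and apply Lemma~\ref{lem:ergodic} to these exponentials, for $h$ rational and finitely supported. We obtain an ergodic Gibbs state $\nu_L$ on the cylinder which satisfies~\eqref{eq:GD} for every finitely supported $h$.

Fix $y$ and a component $i$. Let $\varsigma$ be the spectral measure of the stationary field $z\mapsto\sigma^i_{(y,z)}-\nu_L(\sigma^i_{(y,0)})$. Expand~\eqref{eq:GD} to second order, with $h$ the gradient of a finitely supported function $\psi$ placed in this coordinate. This gives
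\[
\int E(p)^2|\hat\psi(p)|^2\,\varsigma(\mrd p)\leq\frac1\beta\int E(p)|\hat\psi(p)|^2\frac{\mrd p}{(2\pi)^m}\;.
\]
Hence $\varsigma(\mrd p)\leq(\beta E(p))^{-1}\mrd p/(2\pi)^m$ away from $p=0$. By ergodicity, $\varsigma$ has no atom at $0$. Each component therefore has variance at most $G_m/\beta$, and the magnetisation $\mathbf m(y)=\nu_L(\sigma_{(y,0)})$ satisfies
\[
|\mathbf m(y)|^2\geq1-NG_m/\beta\;.
\]

Extend $\mathbf m$ to $\R^N$ by multilinear interpolation. Then $\mathbf m(y+Le_i)=R_i\mathbf m(y)$ for all $y\in\R^N$. In other words, $\mathbf m$ is a section of the direct sum of $N$ M\"obius line bundles over $\R^N/L\Z^N$, one for each coordinate circle. The top Stiefel--Whitney class of this bundle is the product of the $N$ generators of the first cohomology modulo $2$, which is non-zero. Every continuous section therefore has a zero~\cite[Section~4]{MS74}. So there is a unit cube such that $0$ is in the convex hull of the values of $\mathbf m$ at its vertices.

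Translate this cube to $\{0,1\}^N$ and let $L\to\infty$ along a subsequence. The twist is again locally invisible, so the limit is a Gibbs state on $\Z^d$. Both properties of the magnetisation pass to the limit.
\end{proof}

\section{Conserved charges on a cylinder}\label{sec:cylinder}

This section contains two general statements on the cylinder $\Gamma=(\Z/L\Z)^n\times\Z^m$, which do not depend on the action. We write $T_z$ for the shift by $z\in\Z^m$, and ergodicity refers to these shifts. The first statement shows that multiplicative bounds are inherited by ergodic components.

\begin{lemma}\label{lem:ergodic}
Let $\nu$ be a shift-invariant Gibbs state for a shift-invariant, continuous, finite-range interaction on $\Gamma$ with compact metric spin space. Let $\mathcal F$ be a countable family of bounded non-negative measurable functions. Suppose that for each $\Phi\in\mathcal F$ there is $\Delta_\Phi<\infty$ such that
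\[
\nu\Big(\prod_{i=1}^r\Phi\circ T_{z_i}\Big)\leq1
\]
whenever $r\geq1$ and $z_1,\ldots,z_r$ are at mutual distance at least $\Delta_\Phi$. Then there is an ergodic Gibbs state $\nu'$ such that $\nu'(\Phi)\leq1$ for all $\Phi\in\mathcal F$.
\end{lemma}

\begin{proof}
Let $\bar\Phi$ be the conditional expectation of $\Phi$ given the invariant $\sigma$-field. By the ergodic theorem, $\nu(\bar\Phi^r)$ is the limit of the averages of $\nu(\prod_i\Phi\circ T_{z_i})$ over $z_1,\ldots,z_r$ in a growing box. The proportion of tuples which are not well separated tends to zero. Thus $\nu(\bar\Phi^r)\leq1$ for every $r$, which means that $\bar\Phi\leq1$ almost surely. Almost every ergodic component of $\nu$ therefore satisfies all the required bounds. Almost every ergodic component is also a Gibbs state~\cite[Chapter~14]{Georgii}.
\end{proof}

The second statement is a version of Dobrushin's decomposition into walls and ceilings~\cite{Dob72}, in which the position of the sheet is not known in advance. Two sites are adjacent if they are at distance $1$ in the supremum norm. The connected components of a set are called its \emph{clusters}.

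\begin{proposition}\label{prop:charge}
Let $m\geq2$. There exist $\varepsilon_0,C>0$, depending only on $n$ and $m$, such that the following holds. Let $q\colon\Gamma\to\Z$ and $B\subset\Gamma$ be random, jointly stationary and ergodic. Suppose that, for some $\varepsilon\leq\varepsilon_0$,
\begin{enumerate}[label=(\roman*)]
\item\label{h:sparse} $\PP(S\subset B)\leq\varepsilon^{|S|}$ for every finite $S\subset\Gamma$;
\item\label{h:grad} $q(x+e_j)=q(x)$ for all $x\notin B$ and $j>n$;
\item\label{h:even} for every cluster $\CC$ of $B$, every $z\in\Z^m$ and every $j>n$, the sum
\[
\sum_{y\,:\,(y,z)\in\CC}\big(q(y,z+e_j)-q(y,z)\big)
\]
is even.
\end{enumerate}
Then there are deterministic integers $q_\infty(y)$ such that $\PP(q(y,0)\neq q_\infty(y))\leq C\varepsilon$ for every $y$ and, almost surely,
\[
\sum_yq_\infty(y)\equiv\sum_yq(y,0)\pmod2\;.
\]
\end{proposition}

\begin{proof}
The number of connected sets of $s$ sites containing a given site is at most $A^s$, where $A$ depends only on $n+m$. Let $\CC(x)$ be the cluster of $x$, which is empty if $x\notin B$. By~\ref{h:sparse},
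\begin{equation}\label{eq:tail}
\PP(|\CC(x)|\geq s)\leq(A\varepsilon)^s\;.
\end{equation}
We take $\varepsilon_0=1/(2A)$, so that all clusters are finite.

For a cluster $\CC$ and a point $y$, define a $1$-form on $\Z^m$ by
\[
\omega_{\CC,y}(z,j)=\big(q(y,z+e_j)-q(y,z)\big)\,\mathbf 1_{(y,z)\in\CC}\;.
\]
By~\ref{h:grad}, these forms sum over $\CC$ to the gradient of $q(y,\cdot)$. The four sides of a unit square are based at three pairwise adjacent sites, so those of the three which lie in $B$ belong to one cluster. On the sides of the square, $\omega_{\CC,y}$ is therefore either zero or equal to the gradient of $q(y,\cdot)$. It follows that $\omega_{\CC,y}$ is closed, and hence is the gradient of a function $v_\CC(y,\cdot)$.

The form $\omega_{\CC,y}$ is supported in a box of side at most $|\CC|$. Since $m\geq2$, the complement of this box is connected. We may thus normalise $v_\CC(y,\cdot)$ to vanish outside the box, and it is then the unique finitely supported primitive of $\omega_{\CC,y}$. By~\ref{h:even}, the finitely supported function $\sum_yv_\CC(y,\cdot)$ has even increments. It therefore takes only even values.

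If $v_\CC(y,0)\neq0$, then $\CC$ contains a site $(y,z)$ with $|z|_\infty\leq|\CC|$. By~\eqref{eq:tail}, the expected number of clusters with $v_\CC(y,0)\neq0$ is at most
\begin{equation}\label{eq:count}
\sum_{z\in\Z^m}(A\varepsilon)^{\max(1,|z|_\infty)}\leq C\varepsilon\;.
\end{equation}
By stationarity, the sum in
\[
q_\infty(y):=q(y,z)-\sum_\CC v_\CC(y,z)
\]
is almost surely finite for every $z$. The right-hand side has zero gradient, so it does not depend on $z$. It is then a shift-invariant random variable, and is deterministic by ergodicity. The bound on $\PP(q(y,0)\neq q_\infty(y))$ follows from~\eqref{eq:count}. The congruence holds because $\sum_yv_\CC(y,0)$ is even for every $\CC$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGP26} A.~Adhikari, R.~Gheissari and R.~Peled. On the rigidity of sloped height functions in $d\geq3$ and non-crossing surfaces. arXiv:2609.01499 (2026).

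\bibitem{AHPS21} M.~Aizenman, M.~Harel, R.~Peled and J.~Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498 (2021).

\bibitem{ADGP14} R.~Alicandro, L.~De~Luca, A.~Garroni and M.~Ponsiglione. Metastability and dynamics of discrete topological singularities in two dimensions: a $\Gamma$-convergence approach. \emph{Arch. Ration. Mech. Anal.} \textbf{214} (2014), 269--330.

\bibitem{vB75} H.~van Beijeren. Interface sharpness in the Ising system. \emph{Comm. Math. Phys.} \textbf{40} (1975), 1--6.

\bibitem{Borgs84} C.~Borgs. Translation symmetry breaking in four dimensional lattice gauge theories. \emph{Comm. Math. Phys.} \textbf{96} (1984), 251--284.

\bibitem{CG24} I.~Chevyrev and C.~Garban. Villain action in lattice gauge theory. arXiv:2404.09928 (2024).

\bibitem{DKRS00} A.~C.~Davis, T.~W.~B.~Kibble, A.~Rajantie and H.~Shanahan. Topological defects in lattice gauge theories. \emph{J. High Energy Phys.} \textbf{11} (2000), 010.

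\bibitem{Dob72} R.~L.~Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} \textbf{17} (1972), 582--600.

\bibitem{FP83} J.~Fr\"ohlich and C.-E.~Pfister. Spin waves, vortices, and the structure of equilibrium states in the classical XY model. \emph{Comm. Math. Phys.} \textbf{89} (1983), 303--327.

\bibitem{FSS76} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} \textbf{50} (1976), 79--95.

\bibitem{Georgii} H.-O.~Georgii. \emph{Gibbs Measures and Phase Transitions}, second edition. De Gruyter, 2011.

\bibitem{KW91} A.~S.~Kronfeld and U.-J.~Wiese. $SU(N)$ gauge theories with C-periodic boundary conditions (I). Topological structure. \emph{Nuclear Phys. B} \textbf{357} (1991), 521--533.

\bibitem{LAT83} C.~J.~Lobb, D.~W.~Abraham and M.~Tinkham. Theoretical interpretation of resistive transition data from arrays of superconducting weak links. \emph{Phys. Rev. B} \textbf{27} (1983), 150--157.

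\bibitem{MS74} J.~W.~Milnor and J.~D.~Stasheff. \emph{Characteristic Classes}. Princeton University Press, 1974.

\bibitem{SV07} S.~Shlosman and Y.~Vignaud. Dobrushin interfaces via reflection positivity. \emph{Comm. Math. Phys.} \textbf{276} (2007), 827--861.

\end{thebibliography}

\end{document}
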